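\documentclass[11pt, oneside]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm_intro}{Theorem}
\newtheorem{cor_intro}[thm_intro]{Corollary}
\newtheorem{quest_intro}[thm_intro]{Question}

\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rmk}[lemma]{Remark}

\DeclareMathOperator{\Hull}{Hull}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Oct}{Oct}
\DeclareMathOperator{\Sub}{Sub}
\newcommand{\str}{\mathrm{str}}
\newcommand{\sd}{\mathrm{sd}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\h}{\mathfrak{h}}

\title[The Euler class of cubulated manifolds]{The Euler class of a cubulated aspherical manifold is bounded}
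\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Euler class of a closed oriented aspherical manifold is bounded whenever the fundamental group acts properly and cocompactly on a CAT(0) cube complex. The same holds for the manifolds produced by the right-angled reflection group trick. It follows that for these manifolds, in every dimension, vanishing simplicial volume forces vanishing Euler characteristic, as asked by Gromov.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected oriented manifold of dimension $n\ge 1$. Its \emph{simplicial volume} $\|M\|$ is the infimum of the $\ell^1$-norms of the real singular cycles representing the fundamental class \cite{Gro82}. Gromov asked whether
\[
\|M\|=0 \quad\Longrightarrow\quad \chi(M)=0
\]
holds for every \emph{aspherical} $M$ \cite[p.~232]{Gro93}. By duality, this amounts to asking whether the real Euler class of $M$ can be represented by a bounded cocycle; see \cite{LMR22} for a survey.

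On a hyperbolic surface, a bounded representative is obtained by integrating the curvature form over geodesic triangles. The same recipe turns every $2$-form into a bounded class, called a \emph{de Rham class} \cite{BG88}. Bargagnati, Bertolotti, Capovilla and Milizia \cite{BBCM} showed that the multiples of the bounded Euler class are the only de Rham classes fixed by the mapping class group. Thus the Euler class is the one that belongs to the topology of the surface rather than to auxiliary choices. Gromov's question asks whether this bounded class has a counterpart on aspherical manifolds of higher dimension.

The answer is known to be positive in dimension at most three (see \cite{LMR22}), for negatively curved manifolds \cite{Gro82} and more generally for hyperbolic fundamental groups \cite{Min01}, and for locally symmetric spaces of noncompact type \cite{LS06, Buc07}. Other known cases include manifolds with flat tangent bundle \cite{Sul76, Gro82}, convex projective manifolds (see \cite[Section 3.3]{BF26}), manifolds with amenable covers of small multiplicity \cite{Sau09}, and nonpositively curved Riemannian $4$-manifolds \cite{KW25}.

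The combinatorial constructions of aspherical manifolds, such as the reflection group trick \cite{Dav83, Dav08} and cubical hyperbolization \cite{Gro87}, are not covered by these results. Their universal covers may contain complicated families of flats, straight simplices may have unbounded volume, and the simplicial volume can be either zero or positive. Milizia \cite{Mil24} studied Gromov's question for the Davis manifolds associated with flag triangulations of spheres, and left it open already in dimension four. We settle it for these manifolds and for a much larger class.

We call an action of a torsion-free group on a CAT(0) cube complex $X$ \emph{admissible} if $X$ is unbounded, there are finitely many orbits of cubes, edge stabilizers are trivial, and vertex stabilizers have finite classifying spaces. The complex $X$ need not be locally finite.

\begin{thm_intro}\label{thm: main}
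Let $M$ be a closed oriented aspherical manifold whose fundamental group has an admissible action on a CAT(0) cube complex. Then the Euler class of $M$ is bounded. In particular, if $\chi(M)\neq0$ then $\|M\|>0$.
\end{thm_intro}

Free cocompact actions of infinite torsion-free groups are admissible, so we obtain the following corollary.

\begin{cor_intro}\label{cor: cubulated}
Let $M$ be a closed oriented aspherical manifold such that $\pi_1(M)$ acts properly and cocompactly on a CAT(0) cube complex. If $\|M\|=0$, then $\chi(M)=0$.
\end{cor_intro}

Infinite vertex stabilizers are allowed in order to include the reflection group trick, whose definition is recalled in Section \ref{sec: applications}.

\begin{cor_intro}\label{cor: davis}
Let $N$ be any compact aspherical manifold with nonempty boundary, and let $L$ be any flag triangulation of $\partial N$. Let $M$ be a closed oriented manifold obtained from $(N,L)$ by the right-angled reflection group trick. If $\|M\|=0$, then $\chi(M)=0$.
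\end{cor_intro}

\begin{rmk}
Corollary \ref{cor: cubulated} applies to all nonpositively curved cubical manifolds. In general the cube complex may have larger dimension than $M$, and the group need not be virtually special or residually finite. In Corollary \ref{cor: davis} nothing is assumed about the geometry of $\pi_1(N)$, so the right-angled trick cannot produce a counterexample to Gromov's question.
\end{rmk}

\begin{rmk}
When $N$ is a disc, Corollary \ref{cor: davis} answers the question studied in \cite{Mil24}. Namely, the Davis manifolds of a flag sphere $L$ have positive simplicial volume as soon as $\sum_\sigma(-1/2)^{\dim\sigma+1}\neq0$, where $\sigma$ runs over the simplices of $L$, the empty one included.
\end{rmk}

To prove Theorem \ref{thm: main} we do not bound the volume of straight simplices. We show instead that, away from boundedly many cubes, the convex hull of a simplex locally splits off a long interval which is shared by all the faces passing there. We call such a local splitting a \emph{neck}. For each $R\ge1$, the necks of length $R$ form a partially ordered set $\calN_R$ on which the group acts freely (Definition \ref{defn: neck}). Theorem \ref{thm: main} is the combination of the next two statements.

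\begin{thm_intro}\label{thm: euler on necks}
Let $M$ be as in Theorem \ref{thm: main}. If $R$ is large enough, the Euler class of $M$ vanishes on $\calN_R$.
\end{thm_intro}

\begin{thm_intro}\label{thm: criterion}
Let $\Gamma$ be a torsion-free group with an admissible action on a CAT(0) cube complex, and let $k\ge1$. Suppose that a class in $H^k(\Gamma;\R)$ restricts to zero on every vertex stabilizer and vanishes on $\calN_R$ for some $R$. Then the class is bounded.
\end{thm_intro}

\begin{rmk}
Bounded cocycles concentrated near the centre of a triangle go back to Brooks \cite{Bro81}. With unitary coefficients they appear for trees in \cite{MS04} and for cube complexes in \cite{CFI16}. Reducing questions of boundedness to aligned or flat configurations is the idea behind \cite{BM19, Mon24}. Theorem \ref{thm: euler on necks} is a combinatorial relative of the vanishing of the Euler characteristic in the presence of an F-structure of positive rank \cite{CG86}, and its proof averages over signs as in Smillie's refinement of \cite{Sul76}.
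\end{rmk}

We do not answer Gromov's question for arbitrary aspherical manifolds. Even for cubulated ones, our argument gives neither of the following stronger forms of it.

\begin{quest_intro}
In Corollary \ref{cor: cubulated}, does $\|M\|=0$ imply that all the $L^2$-Betti numbers of $M$ vanish?
\end{quest_intro}

\begin{quest_intro}
Is there a constant $C_n$ such that $|\chi(M)|\le C_n\|M\|$ for every closed oriented nonpositively curved cubical $n$-manifold?
\end{quest_intro}

\subsection*{Plan of the paper}
Section \ref{sec: prelim} collects background material and constructs a straightening with bounded coefficients. In Section \ref{sec: necks} we define necks and prove Theorem \ref{thm: euler on necks}. Section \ref{sec: proof} contains the proof of Theorem \ref{thm: criterion}. In Section \ref{sec: applications} we deduce Theorem \ref{thm: main} and its corollaries.

\section{Bounded cohomology and cube complexes}\label{sec: prelim}

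Chains and cochains have real coefficients. Until the end of Section \ref{sec: proof}, $\Gamma$ is a torsion-free group with an admissible action on a CAT(0) cube complex $X$ of dimension $d$.

\subsection{Bounded cohomology of groups}
The cohomology $H^\bullet(\Gamma)$ is computed by the invariant cochains on the standard resolution $\R[\Gamma^{\bullet+1}]$. A class is \emph{bounded} if it is represented by a bounded invariant function on $\Gamma^{k+1}$.

We consider nonnegatively graded chain complexes of $\R\Gamma$-modules with an invariant augmentation. A \emph{$\Gamma$-map} is an equivariant chain map preserving the augmentation. A complex $C$ of free modules has a $\Gamma$-map to every resolution of $\R$, unique up to equivariant homotopy \cite[Section I.7]{Bro82}. Hence each class in $H^k(\Gamma)$ induces a class in $H^k(\Hom_\Gamma(C,\R))$. If the induced class is zero, we say that the class \emph{vanishes on $C$}. If there is a $\Gamma$-map $C\to C'$ of free complexes, a class that vanishes on $C'$ vanishes on $C$.

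For a poset $\calP$, let $C_\bullet(\calP)$ be the chain complex of its order complex. Its basis consists of the \emph{flags} $t_0<\dots<t_p$, and sequences with repetitions are understood to be zero. If $\Gamma$ acts freely on $\calP$, vanishing on $\calP$ means vanishing on $C_\bullet(\calP)$.

\subsection{CAT(0) cube complexes}
We refer to \cite{BH99, Sag14} for background. We regard halfspaces as subcomplexes of $X$, so that the convex subcomplexes are the intersections of halfspaces. Two distinct hyperplanes \emph{cross} if each halfspace of one meets each halfspace of the other, and are \emph{disjoint} otherwise. For a convex subcomplex $Y$, let $\calH(Y)$ be the set of hyperplanes separating two vertices of $Y$. We use the following standard facts.
\begin{itemize}
\item Nonempty convex subcomplexes are contractible. Finitely many pairwise intersecting convex subcomplexes have a common vertex (the Helly property). Consequently $\calH(Y\cap Y')=\calH(Y)\cap\calH(Y')$ if $Y$ meets $Y'$, and the relative position of two hyperplanes of $\calH(Y)$ can be read off in $Y$.
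\item At most $d$ hyperplanes can cross pairwise. Two edges at a vertex span a square if and only if their hyperplanes cross.
\item If $z$ is the vertex of $Y$ nearest to a vertex $y$, every hyperplane separating $y$ from $z$ separates $y$ from $Y$. The combinatorial distance between two cubes is the number of hyperplanes separating them.
\item A combinatorial map between CAT(0) cube complexes that embeds each vertex link as a full subcomplex is an embedding with convex image.
\end{itemize}

Fix a vertex $x_0\in X$. For a nonempty finite subset (or a tuple) $F$ of $\Gamma$, let $\Hull(F)$ be the convex hull of $Fx_0$. It is a finite complex.

Let $c$ be a cube, possibly a vertex. The \emph{depth from $c$} of a hyperplane $h\notin\calH(c)$ is the largest $m$ for which there are halfspaces $\h_1\supsetneq\dots\supsetneq\h_m$, disjoint from $c$, with $\h_m$ bounded by $h$. Hyperplanes in $\calH(c)$ have depth zero. Given an integer $R\ge1$, let $B_c$ be the intersection of the halfspaces that contain $c$ and whose hyperplanes have depth greater than $R$. Then $B_c$ is convex, it contains $c$, and $B_{c'}\subseteq B_c$ whenever $c'\subseteq c$.

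\begin{lemma}\label{lem: windows}
The set $\calH(B_c)$ consists of the hyperplanes of depth at most $R$ from $c$. If $c\subseteq\Hull(F)$, then $\calH(\Hull(F)\cap B_c)$ has at most $d(1+R|F|)$ elements. Every vertex of $\Hull(F)$ lies in at most $d|F|$ edges of $\Hull(F)$.
\end{lemma}
\begin{proof}
Hyperplanes of depth zero belong to $\calH(B_c)$, and those of depth greater than $R$ do not. Let $\h$ be a halfspace disjoint from $c$ whose hyperplane has depth at most $R$. Let $z$ be the vertex of $\h$ nearest to a chosen vertex of $c$. Every halfspace containing $z$ and disjoint from $c$ contains $\h$, so its hyperplane has depth at most $R$. Thus $z\in B_c$, which proves the first claim.

A hyperplane of $\Hull(F)$ of positive depth separates $c$ from some $x\in Fx_0$. Those with a given $x$ and a given depth cross pairwise, so there are at most $d$ of them. Both bounds follow.
\end{proof}

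\subsection{Admissible actions}
Cubes of positive dimension have finite, hence trivial, stabilizers. Each of them is a face of only finitely many cubes, because the action is cocompact. In particular, vertex links are locally finite.

\begin{lemma}\label{lem: blow-up}
There are a free cocompact $\Gamma$-CW complex $\widehat X$ and an equivariant map $\pi\colon\widehat X\to X$ such that $\pi^{-1}(Y)\to Y$ is a homotopy equivalence for every subcomplex $Y$. For $k\geq 1$, a class in $H^k(\Gamma)$ that restricts to zero on all vertex stabilizers is induced by a $\Gamma$-invariant cocycle on $X$.
\end{lemma}
\begin{proof}
Equivariantly replace each vertex $v$ with the universal cover of a finite classifying space of $\Gamma_v$. Proceed by induction on the dimension. For one cube $c$ in each orbit, attach a cell along a cellular homotopy inverse $\partial c\to\pi^{-1}(\partial c)$ of $\pi$, and extend $\pi$ by coning. Then attach the translates of this cell. The gluing lemma for homotopy equivalences gives the first claim.

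The quotient $\widehat X/\Gamma$ is a classifying space for $\Gamma$. A class as in the statement vanishes on $\pi^{-1}(X^{(0)})/\Gamma$, so it comes from a relative class. It remains to note that $\pi$ identifies the cellular chain complexes of the pairs $(\widehat X,\pi^{-1}(X^{(0)}))$ and $(X,X^{(0)})$.
\end{proof}

\subsection{A straightening with bounded coefficients}
Straight simplices in $X$ may contain arbitrarily many cubes. However, we can bound the multiplicity with which each cube occurs. Let $C_\bullet(X)$ be the cubical chain complex.

\begin{lemma}\label{lem: straightening}
There is a $\Gamma$-map $\str\colon\R[\Gamma^{\bullet+1}]\to C_\bullet(X)$ such that $\str(\sigma)$ is supported in $\Hull(\sigma)$ for every tuple $\sigma$, and the coefficients of the chains $\str(\sigma)$ are uniformly bounded.
\end{lemma}
\begin{proof}
Let $e$ be an edge, with hyperplane $h$. Suppose that $h\in\calH(\Hull(\sigma))$ but an endpoint $y$ of $e$ lies outside $\Hull(\sigma)$. Some hyperplane dual to an edge at $y$ separates $y$ from $\Hull(\sigma)$. It crosses $h$, so it is dual to an edge of one of the finitely many squares containing $e$. Hence there is a finite list of halfspaces such that $e\not\subseteq\Hull(\sigma)$ if and only if $\sigma x_0$ lies in one of them.

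Consequently, for each cube $c$ of positive dimension there is a colouring of $\Gamma$ with finitely many colours such that the condition $c\subseteq\Hull(\sigma)$ depends only on the set of colours occurring in $\sigma$. Choose a colour-preserving map $u\colon\Gamma\to\Gamma$ with finite image. Let $p\ge1$, and let $f\colon\Gamma^{p+1}\to\R$ vanish whenever $c\not\subseteq\Hull(\sigma)$. The function
\[
(Tf)(\gamma_0,\dots,\gamma_{p-1})=\sum_{i=0}^{p-1}(-1)^if\bigl(u(\gamma_0),\dots,u(\gamma_i),\gamma_i,\dots,\gamma_{p-1}\bigr)
\]
has the same vanishing property, and the prism identity reads
\begin{equation}\label{eq: prism}
f-\delta Tf=u^*f+T\delta f .
\end{equation}
If $\delta f$ is bounded, so is the right-hand side.

Since hulls are contractible, there is a $\Gamma$-map $\str$ with the required supports, and $\str_p=0$ for $p>d$. We make its coefficients bounded by descending induction on $p$. Suppose that $p\ge1$ and that $\str_{p+1}$ has bounded coefficients. For one oriented $p$-cube $c$ in each orbit, let $f_c(\sigma)$ be the coefficient of $c$ in $\str_p(\sigma)$. Then $\delta f_c$ is the coefficient of $c$ in $\partial\circ\str_{p+1}$. It is bounded, since $c$ is a face of finitely many cubes.

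As $\Gamma$ acts freely on $p$-cubes, the functions $Tf_c$ are the coefficients of an equivariant map $\psi\colon\R[\Gamma^{p}]\to C_p(X)$ with $\psi(\sigma)$ supported in $\Hull(\sigma)$. Replace $\str_p$ by $\str_p-\psi\partial$ and $\str_{p-1}$ by $\str_{p-1}-\partial\psi$. The result is a $\Gamma$-map with the required supports, and by \eqref{eq: prism} its coefficients in degree $p$ are bounded. In degree zero, boundedness follows from equivariance.
\end{proof}

\section{Necks and the Euler class}\label{sec: necks}

Fix an integer $R\ge1$. The \emph{components} of a finite set $J$ of hyperplanes are the connected components of the graph on $J$ in which two hyperplanes are adjacent when they are disjoint. Thus hyperplanes in different components cross. We call $J$ \emph{long} if it contains $R$ pairwise disjoint hyperplanes. This holds if and only if one of its components is long.

We call $J$ \emph{aligned} if there are two vertices $y,z$ separated by every member of $J$. In this case, the set of halfspaces bounded by members of $J$ and containing $z$ is an \emph{orientation} of $J$. In an orientation, the halfspaces of two disjoint hyperplanes are nested, so each determines the other. Therefore a connected aligned set has exactly two orientations, which are opposite.

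\begin{defn}\label{defn: neck}
A \emph{neck} is a triple $\nu=(c,Q,\calJ)$, where $Q\subseteq X$ is a finite convex subcomplex, $c$ is a cube of $Q$, and $\calJ$ is a nonempty set of long aligned components of $\calH(Q)$. We write $(c',Q',\calJ')\le(c,Q,\calJ)$ if:
\begin{itemize}
\item $c'\subseteq c$ and $Q'\subseteq Q$;
\item for every $J\in\calJ$, the set $J\cap\calH(Q')$ is long and all its long components belong to $\calJ'$.
\end{itemize}
The set of necks is denoted by $\calN_R$.
\end{defn}

Geometrically, $Q$ is a product $I_1\times\dots\times I_r\times Q_0$, where the $I_i$ are long irreducible intervals corresponding to the members of $\calJ$. On passing to a smaller neck, an interval may split further and new intervals may appear, but no interval disappears.

If $Q''\subseteq Q'\subseteq Q$ and $J\in\calJ$, every long component of $J\cap\calH(Q'')$ is a component of $J'\cap\calH(Q'')$ for a unique long component $J'$ of $J\cap\calH(Q')$. Hence the relation is transitive, and it is a partial order. The group $\Gamma$ acts freely on $\calN_R$, because $Q$ is finite and contains an edge.

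\subsection{Frames}
The intervals of a neck span a sphere of directions. We cannot expect to choose one direction coherently for all necks. We show that a coherent \emph{average} of directions does exist.

A \emph{frame} of rank $r\ge1$ is a set $O$ with $2r$ elements and a free involution $o\mapsto\bar o$. A \emph{morphism} $f\colon O\to O'$ assigns to the elements of $O$ pairwise disjoint nonempty subsets of $O'$, in such a way that $f(\bar o)=\overline{f(o)}$. For $\varepsilon\subseteq O$ put $f(\varepsilon)=\bigcup_{o\in\varepsilon}f(o)$; this defines composition. We associate two posets with a frame.
\begin{itemize}
\item $\Oct(O)$ consists of the nonempty subsets $\varepsilon\subseteq O$ with $\varepsilon\cap\bar\varepsilon=\emptyset$, ordered by inclusion. It is the face poset of the boundary of a cross-polytope, so its order complex is a sphere of dimension $r-1$.
\item $\Sub(O)$ consists of the \emph{subframes} of $O$. A subframe is a nonempty family of pairwise disjoint nonempty subsets of $O$ that is permuted freely by the involution. We set $U\le U'$ if each member of $U$ is a union of members of $U'$. The family of all singletons is a maximum, so the order complex is contractible.
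\end{itemize}
Both constructions are functorial. A subframe $U$ is itself a frame, with a tautological morphism $U\to O$. If $U<U'$, the rank of $U$ is strictly smaller than that of $U'$.

\begin{lemma}\label{lem: frames}
There are augmentation-preserving chain maps
\[
\varphi\colon C_\bullet(\Sub(O))\to C_\bullet(\Oct(O))
\]
that are natural with respect to all morphisms of frames.
\end{lemma}
\begin{proof}
Call a flag in $\Sub(O)$ \emph{full} if it ends at the maximum. Every flag $U_0<\dots<U_p$ is the image of a unique full flag of $\Sub(U_p)$ under the tautological morphism. Moreover, a morphism $f$ induces an isomorphism of frames $U_p\to f(U_p)$, compatible with the tautological morphisms. To define a natural map in degree $p$, it therefore suffices to define it on full flags, compatibly with isomorphisms.

For $p=0$ take the average of the vertices of $\Oct(O)$. Let $p\ge1$, and assume that $\varphi$ is defined in lower degrees. Choose one pair $(O,\tau)$ in each isomorphism class of frames with a full flag $\tau=(U_0<\dots<U_p)$. The rank $r$ of $O$ is at least $p+1$. Hence $\varphi(\partial\tau)$ is a reduced $(p-1)$-cycle in a sphere of dimension $r-1\ge p$, and so it bounds. This cycle is invariant under the finite group of automorphisms of $(O,\tau)$. Averaging a filling over that group gives an invariant filling, which we take as $\varphi(\tau)$ and transport to the isomorphic pairs.
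\end{proof}

For a neck $\nu=(c,Q,\calJ)$, let $O(\nu)$ be the frame formed by the orientations of the members of $\calJ$. If $\nu'=(c',Q',\calJ')\le\nu$, send an orientation of $J\in\calJ$ to the set of its restrictions to the long components of $J\cap\calH(Q')$. This is a morphism $O(\nu)\to O(\nu')$. By the observation following Definition \ref{defn: neck}, these morphisms are compatible with composition.

An element $\varepsilon\in\Oct(O(\nu))$ is a set of orientations. Let $Z(\varepsilon)$ be the intersection of all the halfspaces occurring in them.

\begin{lemma}\label{lem: carriers}
The subcomplexes $Z(\varepsilon)$ and $Z(\bar\varepsilon)$ are contractible and are separated by at least $R$ hyperplanes. They can only grow if $\varepsilon$ is replaced by a nonempty subset of itself, or by its image in $O(\nu')$ for some $\nu'\le\nu$.
\end{lemma}
\begin{proof}
Two halfspaces in the same orientation have a common vertex by definition. Two halfspaces in orientations of different components meet because their hyperplanes cross. By the Helly property, $Z(\varepsilon)$ and $Z(\bar\varepsilon)$ are nonempty, hence contractible. They are separated by all the hyperplanes of a long component. Finally, both operations in the statement can only remove halfspaces from the intersection.
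\end{proof}

\subsection{Vanishing of the Euler class}
Suppose now that $\Gamma=\pi_1(M)$, where $M$ is a closed oriented aspherical $n$-manifold, not necessarily smooth. The Euler class $e(M)\in H^n(M)=H^n(\Gamma)$ is the restriction to the diagonal of the Thom class of the diagonal in $M\times M$. It satisfies $\langle e(M),[M]\rangle=\chi(M)$; see \cite[Chapter VIII]{Dol72}.

\begin{proof}[Proof of Theorem \ref{thm: euler on necks}]
Let $\widetilde M$ be the universal cover, and let $E=(\widetilde M\times\widetilde M)/\Gamma$. The diagonal inclusion $M\subseteq E$ is a homotopy equivalence. The covering $E\to M\times M$ is a homeomorphism between neighbourhoods of the two diagonals. By excision, the Thom class gives a class in $H^n(E,E\setminus M)$ whose image in $H^n(E)=H^n(\Gamma)$ is $e(M)$. Therefore $e(M)$ vanishes on the singular chain complex of the space of pairs of distinct points of $\widetilde M$.

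Let $\pi\colon\widehat X\to X$ be given by Lemma \ref{lem: blow-up}, and choose an equivariant map $j\colon\widehat X\to\widetilde M$. Then $e(M)$ also vanishes on the singular chain complex $C_\bullet(D)$ of
\[
D=\{(z,z')\in\widehat X\times\widehat X : j(z)\ne j(z')\}.
\]
The action on $\widehat X$ is cocompact and the action on $\widetilde M$ is proper. Hence there are finitely many orbits of pairs of closed cells of $\widehat X$ whose images under $j$ meet. Take $R$ so large that, whenever $j(z)=j(z')$, fewer than $R$ hyperplanes separate $\pi(z)$ from $\pi(z')$. By Lemmas \ref{lem: blow-up} and \ref{lem: carriers}, for every neck $\nu$ and every $\varepsilon\in\Oct(O(\nu))$ the space
\[
D(\varepsilon)=\pi^{-1}(Z(\bar\varepsilon))\times\pi^{-1}(Z(\varepsilon))
\]
is contractible and is contained in $D$.

Let $G$ be a functor from frames to augmented chain complexes. Denote by $K(G)$ the total complex of the double complex
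\[
K_{p,q}(G)=\bigoplus_{\nu_0<\dots<\nu_p}G(O(\nu_p))_q ,
\]
where the sum is over the flags of $\calN_R$. One differential is that of $G$. The other is the alternating sum of the deletions of the $\nu_i$, the last of which uses the morphism $O(\nu_p)\to O(\nu_{p-1})$. This is a complex of free $\R\Gamma$-modules, and for the constant functor $\R$ it equals $C_\bullet(\calN_R)$. The augmentation and Lemma \ref{lem: frames} give $\Gamma$-maps
\[
C_\bullet(\calN_R)\longleftarrow K(C_\bullet\Sub)\longrightarrow K(C_\bullet\Oct).
\]
The first is a quasi-isomorphism, since each $\Sub(O)$ is contractible. As the complexes are free, it has an equivariant homotopy inverse. It is now enough to construct a $\Gamma$-map $K(C_\bullet\Oct)\to C_\bullet(D)$.

A basis element of $K(C_\bullet\Oct)$ consists of a flag $\nu_0<\dots<\nu_p$ and a flag $\varepsilon_0<\dots<\varepsilon_q$ in $\Oct(O(\nu_p))$. Assign to it the space $D(\varepsilon)$, where $\varepsilon$ is the image of $\varepsilon_0$ in $O(\nu_0)$. This assignment is equivariant. By Lemma \ref{lem: carriers}, the space assigned to a basis element contains those assigned to the terms of its boundary. Since these spaces are contractible, the acyclic carrier construction, performed on one basis element in each orbit, gives the required $\Gamma$-map.
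\end{proof}

\section{Proof of Theorem \ref{thm: criterion}}\label{sec: proof}

Fix $k\ge1$ and $R\ge1$. We refine a straight simplex so that each of its pieces remembers both a cube and a face of the simplex. We then show that all but boundedly many pieces determine necks (Lemma \ref{lem: ramsey}), and that the given class has a bounded primitive on those pieces (Lemma \ref{lem: finite model}). After subtracting the coboundary of that primitive, only boundedly many pieces contribute to the cocycle.

Let $\calC$ be the poset of cubes of $X$, whose order complex is the barycentric subdivision of $X$. Let $\calF$ be the poset of nonempty finite subsets of $\Gamma$. Since $\Gamma$ is torsion-free, it acts freely on $\calF$, and hence on the subposet
\[
\calP=\{(c,F)\in\calC\times\calF : c\subseteq\Hull(F)\}
\]
of the product. For $t=(c,F)\in\calP$, set
\[
Q(t)=\Hull(F)\cap B_c,\qquad \calH(t)=\calH(Q(t))=\calH(\Hull(F))\cap\calH(B_c).
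\]
Both increase with $t$.

\begin{defn}\label{defn: thin}
For $t=(c,F)\in\calP$, let $\calJ(t)$ be the set of long aligned components $J$ of $\calH(t)$ with the following property:
\begin{equation}\label{eq: shared}
J\subseteq\calH(\Hull(F'))\quad\text{for every $F'\subseteq F$ such that $\Hull(F')$ meets $c$.}
\end{equation}
We call $t$ \emph{thin} if $\calJ(t)\neq\emptyset$. In this case $\nu(t)=(c,Q(t),\calJ(t))$ is a neck.
\end{defn}

\begin{lemma}\label{lem: thin is hereditary}
If $t$ is thin and $t'\le t$, then $t'$ is thin and $\nu(t')\le\nu(t)$.
\end{lemma}
\begin{proof}
Write $t'=(c',F')$ and let $J\in\calJ(t)$. By \eqref{eq: shared} we have
\begin{equation}\label{eq: restriction}
J\cap\calH(t')=J\cap\calH(B_{c'}).
\end{equation}
This set is a union of components of $\calH(t')$. Each of them is aligned and satisfies \eqref{eq: shared} for $t'$. So we only need to show that the set is long.

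This is clear if $J\subseteq\calH(B_{c'})$. Otherwise some $h\in J$ has depth $m>R$ from $c'$. Let $h_1,\dots,h_m=h$ bound a nested sequence of halfspaces realizing this depth, so that $h_i$ has depth $i$. The hyperplanes $h_1,\dots,h_R$ separate $c'$ from $h$. Since $c'\subseteq Q(t)$ and $h\in\calH(t)$, they belong to $\calH(t)$. They are disjoint from $h$, so they lie in the component $J$. By Lemma \ref{lem: windows} they also lie in $\calH(B_{c'})$.
\end{proof}

\begin{lemma}\label{lem: ramsey}
There is a constant $A$, depending only on $d$, $R$ and $k$, with the following property. If $|F|\le k+1$, there are at most $A$ cubes $c\subseteq\Hull(F)$ for which $(c,F)$ is not thin.
\end{lemma}
\begin{proof}
We show that every sufficiently large family of distinct cubes $c_1,c_2,\dots$ of $\Hull(F)$ contains one for which $t_i=(c_i,F)$ is thin. We repeatedly pass to subfamilies; by Lemma \ref{lem: windows}, the loss at each step is controlled by $d$, $R$ and $k$.

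The $1$-skeleton of $\Hull(F)$ has bounded degree, so we may assume that the cubes are far apart. By Dilworth's theorem, among $m$ hyperplanes separating two cubes at least $m/d$ are pairwise disjoint. Using also the pigeonhole principle, we may assume the following:
\begin{enumerate}
\item\label{item: far} any two of the cubes are separated by $2R$ pairwise disjoint hyperplanes;
\item\label{item: faces} the set of those $F'\subseteq F$ for which $\Hull(F')$ meets $c_i$ does not depend on $i$;
\item\label{item: traces} we have enumerations $\calH(t_i)=\{h_i^1,\dots,h_i^w\}$, with $w$ independent of $i$, and halfspaces $\h_i^a$ bounded by $h_i^a$ such that $\h_i^a\cap Fx_0$ depends only on $a$.
\end{enumerate}
The intersection in (\ref{item: traces}) is a nonempty proper subset of $Fx_0$. Hence, for $i<j$, exactly one of four things happens: $\h_i^a=\h_j^a$, or $\h_i^a\subsetneq\h_j^a$, or $\h_i^a\supsetneq\h_j^a$, or the two hyperplanes cross. Colour the pair $i<j$ by recording which case occurs for each $a$, together with the set of pairs $(a,b)$ such that $h_i^a=h_j^b$. By Ramsey's theorem we may assume that all pairs have the same colour and that at least $d+2\ge3$ cubes remain. The crossing case is then impossible.

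Call an index $a$ \emph{fixed} if $h_i^a$ does not depend on $i$, and \emph{moving} otherwise. If $h_i^a=h_j^b$ for some $i<j$, then this holds for all $i<j$. It follows that $h_1^a=h_3^b=h_2^a$ and $h_2^b=h_1^a=h_3^b$, so both $a$ and $b$ are fixed. Thus, if $a$ is moving, $h_2^a$ belongs neither to $\calH(t_1)$ nor to $\calH(t_3)$.

Let $a$ be moving. After passing to complementary halfspaces if necessary, we have $\h_1^a\supsetneq\h_2^a\supsetneq\h_3^a$. The complex $Q(t_1)$ has a vertex outside $\h_1^a$, and $Q(t_3)$ has a vertex in $\h_3^a$. Therefore $h_2^a$ separates $Q(t_1)$ from $Q(t_3)$.

Let $S=\{h_2^a : a\text{ is moving}\}$. We have just seen that $S$ is aligned. If $\Hull(F')$ meets $c_2$, then by (\ref{item: faces}) it meets $c_1$ and $c_3$, so $S\subseteq\calH(\Hull(F'))$. A hyperplane with a fixed index belongs to both $\calH(t_1)$ and $\calH(t_3)$, so it crosses every member of $S$. Hence $S$ is a union of components of $\calH(t_2)$.

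Finally, take a longest nested sequence $\h_1\supsetneq\dots\supsetneq\h_m$ of halfspaces containing $c_3$ and disjoint from $c_2$. By (\ref{item: far}) we have $m\ge2R$. For $i\le R$, the hyperplane of $\h_i$ has depth $i$ from $c_2$ and depth at least $m-i+1>R$ from $c_3$. So it belongs to $\calH(t_2)\setminus\calH(t_3)=S$. Thus $S$ has a long component, and $t_2$ is thin.
\end{proof}

Let $\calT\subseteq\calP$ be the poset of thin pairs $(c,F)$ with $|F|\le k+1$. Each of $\calP$, $\calT$ and $\calN_R$ projects to $\calC$. We use a subscript $\Gamma$ for coinvariants.

\begin{lemma}\label{lem: finite model}
There is a chain map $\rho\colon C_\bullet(\calT)_\Gamma\to C_\bullet(\calN_R)_\Gamma$ that commutes with the projections to $C_\bullet(\calC)_\Gamma$ and takes only finitely many values on flags.
\end{lemma}
\begin{proof}
By Lemma \ref{lem: windows}, the complexes $Q(t)$ with $t\in\calT$ have a bounded number of cubes. If the action on $X$ is free, they fall into finitely many orbits, and the map induced by $t\mapsto\nu(t)$ works. In general $Q(t)$ may pivot in infinitely many ways about a cut vertex with infinite stabilizer. We will move it to a standard position.

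\smallskip
\emph{Hinges.} A \emph{hinge} at a vertex $v$ is an unordered pair $\{\alpha,\beta\}$ of nonempty simplices of the link of $v$ in $X$ whose distance in the $1$-skeleton of the link is at least $4$, possibly infinite. The group $\Gamma$ acts freely on hinges. We can choose elements $g(\alpha,\beta)\in\Gamma_v$, one for each ordered hinge, such that
\[
g(\beta,\alpha)=g(\alpha,\beta)^{-1},\qquad g(\gamma\alpha,\gamma\beta)=\gamma\, g(\alpha,\beta)\,\gamma^{-1},
\]
and such that the pairs $\{\alpha,g(\alpha,\beta)\beta\}$ are hinges lying in finitely many orbits. Indeed, the orbit of $\alpha$ and the orbit of $\beta$ divide the ordered hinges into finitely many classes. Pick a model in each class. For one hinge in each $\Gamma$-orbit, choose an ordering $(\alpha,\beta)$ and choose $g(\alpha,\beta)$ so that $(\alpha,g(\alpha,\beta)\beta)$ is a translate of the model. Then extend by the displayed rules.

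Let $t\in\calT$ and $Q=Q(t)$. If $\calH(Q)$ has several components, then $Q$ is a nontrivial product. Each vertex link in $Q$ is then a join, of diameter at most $2$. Otherwise $\calH(Q)$ is aligned, say by vertices $y,z$. At each vertex of $Q$, the edges pointing towards $y$ span a simplex of the link, and so do those pointing towards $z$. So each link in $Q$ is either connected of diameter at most $3$, or a disjoint union of two simplices. In all cases, the link of a vertex in $Q$ either is a hinge or has diameter at most $5$ in the link in $X$.

\smallskip
\emph{Standard position.} The vertices of $Q$ whose links are hinges are cut vertices. They divide $Q$ into pieces arranged along a tree. Choose an element $\gamma_P\in\Gamma$ for each piece $P$ so that
\[
\gamma_{P'}=\gamma_P\, g(\alpha,\beta)
\]
whenever $P$ and $P'$ meet in a hinge with $\alpha$ on the side of $P$ and $\beta$ on the side of $P'$. The maps $\gamma_P|_P$ fit together into a map $\iota_t\colon Q\to X$. It embeds each link as a full subcomplex, so it is an embedding with convex image. It is unique up to composition with an element of $\Gamma$, and $\iota_t\circ\gamma^{-1}$ is a possible choice of $\iota_{\gamma t}$.

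The pairs of edges sharing a vertex in the complexes $\iota_t(Q(t))$ lie in finitely many orbits. This follows from the choice of $g$ at the hinges and from the local finiteness of links at the other vertices. These complexes are connected and of bounded size, and edge stabilizers are trivial. Hence the complexes $\iota_t(Q(t))$ themselves lie in finitely many orbits.

\smallskip
\emph{Compatibility.} Let $t'=(c',F')\le t$ and $Q'=Q(t')$. We claim that $\iota_t|_{Q'}$ is a possible choice of $\iota_{t'}$. If a vertex $v\in Q'$ has connected link in $Q$, that link has diameter at most $3$, so the link of $v$ in $Q'$ is not a hinge. Suppose instead that the link in $Q$ is a disjoint union $\alpha\sqcup\beta$. It suffices to show that the link in $Q'$ either equals $\alpha\sqcup\beta$ or is contained in one of the two simplices.

In this case $\calH(Q)$ is the only member of $\calJ(t)$. By \eqref{eq: restriction}, an edge of $Q$ at $v$ lies in $Q'$ exactly when its hyperplane has depth at most $R$ from $c'$. Write $Q=Q_\alpha\cup Q_\beta$, where the two sides meet only at $v$, and assume that $c'\subseteq Q_\alpha$. Let $m$ be the largest length of a nested sequence of halfspaces containing $v$ and disjoint from $c'$. Every hyperplane dual to an edge at $v$ has depth at most $m+1$. No hyperplane meets both $Q_\alpha$ and $Q_\beta$, so every halfspace containing $v$ and disjoint from $c'$ contains $Q_\beta$. Hence the hyperplanes corresponding to the vertices of $\beta$ have depth exactly $m+1$. If one of them belongs to $\calH(Q')$, then $m+1\le R$ and the link in $Q'$ is all of $\alpha\sqcup\beta$. This proves the claim.

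By the Helly property, the definition of a neck and the order between necks are preserved by embeddings with convex image. Using Lemma \ref{lem: thin is hereditary}, we may thus set
\[
\rho(t_0<\dots<t_p)=\bigl(\iota_{t_p}\nu(t_0)\le\dots\le\iota_{t_p}\nu(t_p)\bigr).
\]
This is well defined on coinvariants and takes finitely many values. It is a chain map by the claim. It commutes with the projections because $\iota_{t_p}$ agrees with an element of $\Gamma$ on the cube of $t_p$, which contains the cubes of all the $t_i$.
\end{proof}

\begin{lemma}\label{lem: refined straightening}
There are a $\Gamma$-map $s\colon\R[\Gamma^{\bullet+1}]\to C_\bullet(\calP)$ and a constant $A'$ such that, for every $\sigma\in\Gamma^{k+1}$, the chain $s(\sigma)$ is the sum of a chain in $C_k(\calT)$ and a chain of $\ell^1$-norm at most $A'$.
\end{lemma}
\begin{proof}
Choose equivariantly an element $\gamma_F\in F$ for every $F\in\calF$. Let $\str'\colon\R[\Gamma^{\bullet+1}]\to C_\bullet(\calC)$ be the map of Lemma \ref{lem: straightening} followed by barycentric subdivision. Define
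\[
s'(F_0<\dots<F_p)=\sum_{i=0}^p\str'(\gamma_{F_0},\dots,\gamma_{F_i})\times(F_i<\dots<F_p),
\]
where $\times$ is the shuffle product with values in $C_\bullet(\calC\times\calF)$. This is a $\Gamma$-map, being a composition of the Alexander--Whitney map, a tensor product of chain maps, and the shuffle map. The first factor of the $i$-th term is supported in $\Hull(F_i)$, so $s'$ takes values in $C_\bullet(\calP)$. Put $s=s'\circ\sd$, where $\sd\colon\R[\Gamma^{\bullet+1}]\to C_\bullet(\calF)$ is barycentric subdivision.

Let $\sigma\in\Gamma^{k+1}$. By Lemma \ref{lem: straightening}, the coefficients of $s(\sigma)$ are bounded independently of $\sigma$. Its flags involve only pairs $(c,F)$ in which $F$ consists of entries of $\sigma$. By Lemma \ref{lem: thin is hereditary}, such a flag lies in $\calT$ as soon as its largest element is thin. By Lemma \ref{lem: ramsey}, there are at most $2^{k+1}A$ possibilities for a largest element that is not thin. Each has at most $3^d2^{k+1}$ elements below it. Thus only boundedly many flags of $s(\sigma)$ lie outside $\calT$.
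\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: criterion}]
By Lemma \ref{lem: blow-up}, the given class is induced by an invariant cocycle $\omega$ on $C_k(\calC)$. This cocycle takes finitely many values on flags. Since the class vanishes on $\calN_R$, the pull-back of $\omega$ to $\calN_R$ equals $\delta b$ for an invariant cochain $b$. By Lemma \ref{lem: finite model}, $b\circ\rho$ is a bounded invariant primitive of the pull-back of $\omega$ to $\calT$. Extend it to a cochain $b'$ on $\calP$, giving it the value zero on flags not contained in $\calT$.

Let $\omega_\calP$ be the pull-back of $\omega$ to $\calP$. The invariant cocycle $\omega_\calP-\delta b'$ is bounded on flags and vanishes on $C_k(\calT)$. By Lemma \ref{lem: refined straightening},
\[
(\omega_\calP-\delta b')\circ s\colon\Gamma^{k+1}\to\R
\]
is a bounded invariant cocycle. It is cohomologous to $\omega_\calP\circ s$, which is the pull-back of $\omega$ under a $\Gamma$-map $\R[\Gamma^{\bullet+1}]\to C_\bullet(\calC)$. Hence it represents the given class.
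\end{proof}

\section{Simplicial volume and the reflection group trick}\label{sec: applications}

\begin{proof}[Proof of Theorem \ref{thm: main}]
The group $\Gamma=\pi_1(M)$ is torsion-free, since $M$ is aspherical. As $X$ is unbounded and the action is cocompact, every vertex stabilizer $\Gamma_v$ has infinite index. The corresponding cover of $M$ is a connected noncompact aspherical $n$-manifold, so $H^n(\Gamma_v)=0$. By Theorem \ref{thm: euler on necks}, the Euler class vanishes on $\calN_R$ for large $R$. It is therefore bounded by Theorem \ref{thm: criterion}.

A bounded group cocycle gives a bounded singular cocycle $f$ on $M$ representing $e(M)$. Evaluating $f$ on fundamental cycles yields $|\chi(M)|\le\|f\|_\infty\|M\|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: cubulated}]
The group $\pi_1(M)$ is infinite and torsion-free. A proper cocompact action is therefore free, and the cube complex is unbounded. So the action is admissible.
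\end{proof}

We now recall the reflection group trick from \cite[Section 11.1]{Dav08}. Let $N$ be a compact connected aspherical manifold with nonempty boundary, and let $L$ be a flag triangulation of $\partial N$. Let $W$ be the right-angled Coxeter group with one generator for each vertex of $L$, in which two generators commute when the vertices are adjacent. Gluing copies of $N$ indexed by $W$ along the closed stars of the vertices of $L$ in its barycentric subdivision gives an aspherical manifold $\mathcal U$. The group $W$ acts on $\mathcal U$ properly and cocompactly. The manifolds \emph{obtained from $(N,L)$} are the quotients of $\mathcal U$ by torsion-free subgroups of finite index in $W$, together with their connected finite covers.

Let $\widetilde L$ be the preimage of $L$ in the universal cover of $N$. It is a flag complex, and $\pi_1(N)$ acts on its right-angled Coxeter group $\widetilde W$ by permuting the generators. The fundamental group of each manifold obtained from $(N,L)$ is a torsion-free subgroup of finite index in $\widetilde W\rtimes\pi_1(N)$ \cite[Section 11.1]{Dav08}.

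\begin{proof}[Proof of Corollary \ref{cor: davis}]
Let $X$ be the Davis complex of $\widetilde W$. This is the CAT(0) cube complex whose $1$-skeleton is the Cayley graph of $\widetilde W$ and whose vertex links are copies of $\widetilde L$. It is unbounded, since $\widetilde L$ is not a simplex.

The group $\widetilde W\rtimes\pi_1(N)$ acts on $X$, transitively on vertices, and the stabilizer of the base vertex is $\pi_1(N)$. Since $\pi_1(N)$ acts freely and cocompactly on $\widetilde L$, there are finitely many orbits of cubes and edge stabilizers have order two. Restrict this action to the torsion-free finite-index subgroup $\pi_1(M)$. There are still finitely many orbits of cubes, and edge stabilizers become trivial. The vertex stabilizers are fundamental groups of finite covers of $N$, so they have finite classifying spaces. The action is therefore admissible, and Theorem \ref{thm: main} applies.
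\end{proof}

\end{document}
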